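\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,cite,hyperref}

\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Blowup for the defocusing DMNLS]{Finite-time blowup for the defocusing\\ dispersion-managed NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
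We construct solutions of the defocusing dispersion-managed nonlinear Schr\"odinger equation on $\R^3$ that blow up in finite time from Schwartz data. The power $p$ ranges over an interval $(8,8+\eps_0)$. The data can be arbitrarily small in the weighted energy space and in every Sobolev space below the critical one. The same holds for a large class of dispersion maps and for any average dispersion. The blowup is asymptotically self-similar. Its profile bifurcates from a critical point of the $\dot H^1$ Strichartz functional, which we prove to be nondegenerate.
\end{abstract}

\maketitle

\section{Introduction}

We study the defocusing dispersion-managed nonlinear Schr\"odinger equation (NLS), or Gabitov--Turitsyn equation,
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\int_0^1e^{-i\sigma\Delta}\bigl[|e^{i\sigma\Delta}u|^pe^{i\sigma\Delta}u\bigr]\,d\sigma,\qquad (t,x)\in\R\times\R^3.
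\end{equation}
Equations of this form come from averaging an NLS with large, rapidly alternating dispersion; see \cite{GT,CHuL}. Solutions conserve the mass and the positive energy
\[
\tfrac12\int|\nabla u|^2\,dx+\tfrac1{p+2}\int_0^1\!\!\int|e^{i\sigma\Delta}u|^{p+2}\,dx\,d\sigma,
\]
so they stay bounded in $H^1$. The critical regularity for the local theory is
\[
s_c=\tfrac32-\tfrac2p.
\]

Kawakami and Murphy \cite{KM} proved that for $\frac43<p\le4$ every solution with data in $\Sigma=\{f\in H^1:xf\in L^2\}$ is global and scatters, with analogous results in the other dimensions. They also observed that the average in $\sigma$ makes the local theory better than that of the usual NLS. For larger even powers, Kowalski \cite{Kowalski} proved local well-posedness and small-data scattering in $\dot H^{s_c}$, and norm inflation in $H^s$ for $1\le s<\frac32-\frac4p$. Blowup is known for the focusing sign, by virial arguments \cite{CHoL,KM}. To our knowledge, it has remained open, in every dimension, whether a regular solution of the defocusing equation can break down. We show that it can.

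\bigskip

\textbf{Blowup for the defocusing equation.} For the powers considered here, \eqref{nls} is locally well-posed in $H^2$, with uniqueness in $C_tH^2_x$ (see Section~\ref{S:pre}).

\begin{theorem}[Defocusing blowup]\label{T1}
There is $\eps_0>0$ with the following property. Let $8<p<8+\eps_0$, $0<T<1$, $s<s_c$ and $\eta>0$. Then there is a radial Schwartz function $u_0$ with
\[
\|u_0\|_\Sigma+\|u_0\|_{H^s}<\eta
\]
such that the $H^2$ solution of \eqref{nls} with $u|_{t=0}=u_0$ has maximal forward lifespan $[0,T)$. Moreover,
\begin{equation}\label{rates}
\lim_{t\uparrow T}(T-t)^{\frac1p}\|u(t)\|_{\dot H^{s_c}}\in(0,\infty),\qquad
\lim_{t\uparrow T}\ \sup_{\sigma\in[0,1]}\|e^{i\sigma\Delta}u(t)\|_{L^\infty}=\infty.
\end{equation}
\end{theorem}

Thus the large-data theory of \cite{KM} does not extend to all powers, and smallness below the critical regularity does not even ensure global existence. The first rate in \eqref{rates} matches the lifespan $\|u_0\|_{\dot H^{s_c}}^{-p}$ in the local theory of \cite{Kowalski}. The proof also shows that the blowup persists under small radial perturbations, after a correction from a finite-dimensional space.

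For the usual defocusing NLS, blowup was discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} in dimensions $d\ge5$, and recently obtained in lower dimensions in \cite{BCGS}. The approach of \cite{MRRS} relies on the hydrodynamic form of a local nonlinearity, which is not available for \eqref{nls}. Our mechanism is different and is created by the averaging itself.

\bigskip

\textbf{Other dispersion maps.} The singularity forms at a single value of $\sigma$, and the sign of the equation plays no role in it. Put $F_p(w)=|w|^pw$ and
\[
N_\psi(u)=\int_\R e^{-i\sigma\Delta}F_p(e^{i\sigma\Delta}u)\,\psi(\sigma)\,d\sigma.
\]
A general dispersion map leads to the equation
\begin{equation}\label{gen}
i\partial_tu+d_{\rm av}\Delta u=N_\psi(u).
\end{equation}

\begin{theorem}[General dispersion maps]\label{T2}
Let $8<p<8+\eps_0$ and $d_{\rm av}\in\R$. Let $\psi:\R\to\R$ be bounded and measurable. Assume that for some $\sigma_0$ we have $\psi(\sigma_0)\neq0$ and $|\psi(\sigma)-\psi(\sigma_0)|\lesssim|\sigma-\sigma_0|$. Then the conclusions of Theorem~\ref{T1} hold for \eqref{gen}, for every $T>0$ such that $|d_{\rm av}|T$ is sufficiently small. The supremum in \eqref{rates} is now taken over any neighborhood of $\sigma_0$.
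\end{theorem}

\bigskip

\textbf{Self-similar profiles.} Write $N$ for $N_\psi$ with $\psi\equiv1$. Murphy \cite{Murphy} suggested that a nonlinearity of this kind should govern small scales and be relevant to blowup. Since $N$ commutes with $e^{it\Delta}$, the Laplacian can be removed from the limiting equation. This leaves $i\partial_tv=N(v)$, a higher-power version of the continuous resonant equation of \cite{FGH,BGHS}. It has two independent scaling symmetries, so the exponent of a self-similar solution is an unknown of the problem.

\begin{theorem}[Self-similar profiles]\label{T3}
For $8<p<8+\eps_0$ there are $\mu=\alpha+i\omega$ with $|\alpha-\frac12|\le\frac1{20}$ and a nonzero radial function $U\in\dot H^{11/10}\cap\dot H^2$ such that
\begin{equation}\label{profile}
i(\mu+x\cdot\nabla)U=N(U).
\end{equation}
As $p\downarrow8$ we have $\mu\to\frac12+i\omega_*$, where $2\omega_*=e^{-\pi\omega_*}$.
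\end{theorem}

After a change of frame and a rescaling, the solutions in Theorems~\ref{T1} and~\ref{T2} converge to $U$; see \eqref{ansatz}.

Self-similar profiles have been obtained by bifurcation from a soliton for slightly mass-supercritical focusing equations \cite{Koch,BMR}; see also \cite{MRS}. We bifurcate instead at the power where the potential energy has the scaling of $\dot H^1$. The soliton then has infinite mass, and on large scales it acts as a point source. The matching conditions involve a quotient of Gamma functions, as they do for the NLS with a point nonlinearity \cite{HolmerLiu}.

\bigskip

\textbf{A nondegenerate soliton.} The bifurcation starts from the following solution.

\begin{theorem}[Nondegeneracy]\label{T4}
Let $p=8$. There is a real radial $Q\in\dot H^1(\R^3)$ such that
\[
-\Delta Q=N(Q)\qtq{and}\lim_{\xi\to0}|\xi|^2\hat Q(\xi)>0,
\]
and such that the kernel of $-\Delta-N'(Q)$ in $\dot H^1_{\rm rad}$ is the real span of $iQ$, $\frac12Q+x\cdot\nabla Q$ and $i\Delta Q$.
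\end{theorem}

The function $Q$ is a local maximizer, among real radial functions, of the quotient $\|e^{i\sigma\Delta}u\|_{L^{10}}/\|u\|_{\dot H^1}$. Maximizers of this quotient exist \cite{Shao}, but we know of no formula for them, and ODE methods do not apply. Following an idea of Hundertmark and Zharnitsky \cite{HZ}, we write the tenth power of the Strichartz norm as a quadratic form in a tensor power. We then show that this form is close to the projection onto radial functions on $\R^5$, which we analyze in the Hermite basis. Such expansions were used for Gaussian maximizers in \cite{DMR,Goncalves}. All the constants can be checked by hand.

The number $\eps_0$ is not explicit, and our method leaves open the ranges $4<p\le8$ and $p\ge8+\eps_0$.

\subsection{Organization of the paper}
Section~\ref{S:pre} contains notation and the basic nonlinear estimates. Theorem~\ref{T4} is proved in Section~\ref{S:T4} and Theorem~\ref{T3} in Section~\ref{S:T3}. In Section~\ref{S:T1} we pass from the profile to solutions with Schwartz data, which proves Theorems~\ref{T1} and~\ref{T2}.

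\section{Preliminaries}\label{S:pre}

Throughout, $8\le p\le9$. Function spaces are regarded as real vector spaces, and derivatives of nonlinear maps are real derivatives. For $z=(\sigma,x)\in\R^{1+3}$ we set $|z|=|\sigma|^{1/2}+|x|$ and $\jz=1+|z|$. Thus $\jz^{-a}\in L^q$ when $aq>5$.

We identify a radial function $u$ on $\R^3$ with the function $n$ on $(0,\infty)$ defined by
\[
u(x)=\int_0^\infty j(\rho|x|)\,n(\rho)\,d\rho,\qquad j(t)=\frac{\sin t}t.
\]
Then $n$ is a positive multiple of $\rho^2\hat u$, and $\|u\|_{\dot H^s}^2=2\pi^2\|\rho^{s-1}n\|_{L^2}^2$. We write
\[
D=\rho\partial_\rho\qtq{and}\langle f,g\rangle=\Re\int_0^\infty f\bar g\,d\rho.
\]
The operator $x\cdot\nabla$ corresponds to $-1-D$. Our main space is
\[
X=(\dot H^{11/10}\cap\dot H^2)_{\rm rad},\qquad\|n\|_X=\|(\rho^{1/10}+\rho)n\|_{L^2}.
\]
Note that $X\subset L^1(d\rho)$. Define
\[
\E n(z)=\int_0^\infty e^{-i\sigma\rho^2}j(\rho|x|)n(\rho)\,d\rho,\qquad
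\E^*G(\rho)=\int e^{i\sigma\rho^2}j(\rho|x|)G(z)\,dz,
\]
and $\T_p(n)=\E^*F_p(\E n)$. Then $\E n=e^{i\sigma\Delta}u$, and $N(u)$ corresponds to $\frac{\rho^2}{2\pi^2}\T_p(n)$.

The Strichartz estimates and Sobolev embedding give
\begin{equation}\label{str}
\|e^{i\sigma\Delta}u\|_{L^q(\R^{1+3})}\lesssim\|u\|_{\dot H^{\frac32-\frac5q}},\qquad\tfrac{10}3\le q<\infty.
\end{equation}
In particular $\E:L^2\to L^{10}$. By duality $\|\rho\,\E^*G\|_{L^2}\lesssim\|G\|_{L^{10/7}}$, and hence
\begin{equation}\label{dual}
\|\E^*G\|_{X\cap L^2\cap L^\infty}\lesssim\|G\|_{L^1\cap L^{10/7}}.
\end{equation}
We also use that $e^{i\sigma\Delta}:\dot H^s\to L^2_{\rm loc}(\R^{1+3})$ is compact for $0\le s<\frac32$. This is a standard consequence of local smoothing \cite{CS} and Rellich's theorem.

Let $B=L^{25/2}\cap L^\infty(\R^{1+3})$. For a weight $a(z)\ge0$ define
\begin{align*}
[w]_a&=\|aw\|_B+\|a\nabla w\|_{B+L^{10}}+\|a\Delta w\|_{B+L^{10/3}},\\
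\|G\|_{(a)}&=\bigl\|a\,(|G|+|\nabla G|+|\Delta G|)\bigr\|_{L^{10/7}},
\end{align*}
where the derivatives are in $x$. We abbreviate $\|G\|_*=\|G\|_{(\jz^4)}$. By \eqref{str} and its dual,
\begin{equation}\label{basic}
[\E n]_1\lesssim\|n\|_X,\qquad\Bigl\|\int e^{-i\sigma\Delta}G(\sigma)\psi(\sigma)\,d\sigma\Bigr\|_{H^2}\lesssim\|G\|_{(|\psi|)}.
\end{equation}

\begin{lemma}[Product estimate]\label{L:prod}
Let $k\in\{0,1,2\}$ and $\theta\in\{0,\frac14\}$. If the weights $A,a$ satisfy $A|w|^\theta\le a^{p+1-k-\theta}$, then
\[
\|F_p^{(k)}(w)[w_1,\dots,w_k]\|_{(A)}\lesssim[w]_a^{p+1-k-\theta}\prod_{l=1}^k[w_l]_1.
\]
\end{lemma}

\begin{proof}
By the chain rule, each term is bounded by a product of $p+1$ factors, counted with fractional multiplicity. The product contains at most two gradients or one Laplacian, and at least five factors equal $|w|$. Use the hypothesis to remove $|w|^\theta$ and to attach one weight $a$ to each remaining factor involving $w$.

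After splitting the sum spaces, we have $m=p+1-\theta\ge\frac{35}4$ factors. All of them lie in $B$, except possibly one or two in $L^{10}$, or one in $L^{10/3}$. H\"older's inequality puts the product in $L^{10/7}$ if the factors in $B$ are measured in $L^q$, with $q$ equal to
\[
\tfrac{10m}7,\qquad\tfrac{5(m-1)}3,\qquad2(m-2),\qquad\tfrac{5(m-1)}2
\]
in the four cases. Each of these exponents is at least $\frac{25}2$.
\end{proof}

\begin{lemma}\label{L:N}
For bounded $\psi$, the map $N_\psi:X\to H^2$ is $C^1$. On bounded subsets of $X$, its derivative is Lipschitz with constant $O(\|\psi\|_{L^\infty})$, and
\begin{equation}\label{Nsmall}
\|N_\psi(u)\|_{H^2}+\|N_\psi'(u)\|_{X\to H^2}\lesssim\bigl\|\psi\,|e^{i\sigma\Delta}u|^{1/4}\bigr\|_{L^\infty}.
\end{equation}
For each $u\in X$, the operator $N'(u):X\to H^2$ is compact.
\end{lemma}

\begin{proof}
All claims but the last follow from \eqref{basic}, Lemma~\ref{L:prod} and Taylor's formula. For the last, the continuity of $N'$ lets us assume that $u$ is Schwartz. Then $w=e^{i\sigma\Delta}u$ has bounded derivatives and tends to zero as $|z|\to\infty$.

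Let $\phi_k\rightharpoonup0$ in $X$. By Lemma~\ref{L:prod} with $\theta=\frac14$, the contribution of $\{|z|>R\}$ to $\|F_p'(w)\E\phi_k\|_{(1)}$ tends to zero as $R\to\infty$, uniformly in $k$. On $\{|z|\le R\}$, the functions $\E\phi_k$, $\nabla\E\phi_k$ and $\Delta\E\phi_k$ tend to zero in $L^2$.
\end{proof}

Radial symmetry was not used in these bounds, so $N_\psi$ is locally Lipschitz on $H^2(\R^3)$. The Picard theorem, applied to $e^{-id_{\rm av}t\Delta}u$, gives the local well-posedness of \eqref{gen} in $H^2$.

Finally, decay of $G$ gives regularity of $\E^*G$. Set
\[
\|f\|_Y=|f(0)|+\sum_{k=0}^2\|\rho^{-1}D^k(f-f(0))\|_{L^2}.
\]

\begin{lemma}\label{L:weight}
Let $G$ be radial in $x$ with $\|G\|_*\le1$, and let $f=\E^*G$. Then $f$ is continuous on $[0,\infty)$, $|Df(\rho)|\lesssim\rho$ for $\rho\le1$, and
\[
\|f\|_{L^\infty}+\|(1+\rho^3)f\|_{L^2}+\|\rho Df\|_{L^2}+\|f\|_Y\lesssim1.
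\]
\end{lemma}

\begin{proof}
Write $\widetilde H(\xi)=\int e^{i\sigma|\xi|^2-ix\cdot\xi}H\,dz$, so that $f(|\xi|)=\widetilde G(\xi)$. For $k=1,2$, the function $D^kf$ is a finite sum of terms $P(\xi)\widetilde{mG}(\xi)$. Here $m$ is a monomial in $(\sigma,x)$ of degree $l\in[1,2k]$, with $\sigma$ counted twice, and $P$ is a homogeneous polynomial of degree $l$.

For $0\le l\le4$ the dual Strichartz estimate gives
\[
\|(1+|\xi|^2)\widetilde{mG}\|_{L^2(\R^3)}\lesssim\|(1-\Delta)(mG)\|_{L^{10/7}}\lesssim1.
\]
For $l\le2$ we also have $\|mG\|_{L^1}\lesssim1$, since $\jz^{-2}\in L^{10/3}$. The first bound controls $\rho^3f$, $\rho Df$ and $\rho^{-1}D^2f$ in $L^2(1,\infty)$. On $(0,1)$, the terms with $l\in\{1,2\}$ are $O(\rho)$ by the second bound, and those with $l\ge3$ lie in $\rho L^2(d\rho)$ by the first. The remaining claims follow from \eqref{dual} and Hardy's inequality $\|\rho^{-1}(f-f(0))\|_{L^2}\le2\|f'\|_{L^2}$.
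\end{proof}

\section{A nondegenerate soliton at the power $p=8$}\label{S:T4}

Here we prove Theorem~\ref{T4}. Up to a constant factor, the equation for $Q$ reads $n=\T_8(n)$ with $n\in L^2(0,\infty)$. It is invariant under multiplication by $e^{it}$ and $e^{it\rho^2}$, and under the dilations $n^\lambda(\rho)=\lambda^{1/2}n(\lambda\rho)$.

We regard functions on $(0,\infty)$ as even functions when convenient. Let $g$ be uniformly distributed on $S^4$, and put $J_r(g)=\prod_{i=1}^5j(rg_i)$. Polar coordinates in $\R^5$ give
\[
(\E n)^5(\sigma,x)=c\int_0^\infty e^{-i\sigma a^2}\,\EE_g\bigl[J_{a|x|}(g)\,n^{\otimes5}(ag)\bigr]\,a^4\,da.
\]
By Plancherel's theorem in $\sigma$ and the substitution $r=a|x|$,
\[
\|\E n\|_{L^{10}}^{10}=c'\int_0^\infty\!\!\int_0^\infty\bigl|\EE_g[J_r(g)\,n^{\otimes5}(ag)]\bigr|^2r^2\,dr\,a^4\,da.
\]
On $L^2(S^4)$, with the probability measure, define the nonnegative operator
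\[
Kf=\frac2{3\pi}\int_0^\infty\EE_g[J_rf]\,J_r\,r^2\,dr,\qtq{and set}k_0=\EE_g[K1].
\]
Let $\KK$ be the operator $K/k_0$ acting in the angular variable on $L^2(\R_+^5)$. Then
\[
\PP(n):=\langle\KK n^{\otimes5},n^{\otimes5}\rangle
\]
is a constant multiple of $\|\E n\|_{L^{10}}^{10}$. Let $\Pi$ be the orthogonal projection onto the radial functions in $L^2(\R_+^5)$.

\begin{lemma}\label{L:K}
If $\|\Phi\|=1$ and $\beta=\|(1-\Pi)\Phi\|$, then
\begin{equation}\label{Kform}
\langle\KK\Phi,\Phi\rangle\le1+0.172\,\beta\sqrt{1-\beta^2}-0.69\,\beta^2.
\end{equation}
Consequently $\langle\KK\Phi,\Phi\rangle$ is always at most $1.011$, is less than $1$ if $\beta\ge\frac14$, and is at most $0.85$ if $\beta\ge0.59$.
\end{lemma}

\begin{proof}
We will show that
\begin{equation}\label{three}
k_0\ge0.4,\qquad\operatorname{tr}K\le\tfrac\pi6,\qquad\|K1-k_0\|_{L^2(S^4)}\le\tfrac{\pi^2}{288}.
\end{equation}
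Granting this, write $\KK$ in block form with respect to $\Pi$ and $1-\Pi$. The first diagonal block is the identity. The off-diagonal blocks have norm at most $\pi^2/(288k_0)<0.086$. The second diagonal block has norm at most $(\operatorname{tr}K-k_0)/k_0<0.31$. This gives \eqref{Kform}. The consequences follow from $\beta\sqrt{1-\beta^2}\le\min(\beta,\frac12)$.

To prove \eqref{three}, let $y,y'$ be uniform on $[-1,1]^5$ and let $e_1,\dots,e_5$ be uniform on $S^2$, all independent. For $\xi\in\R^3$,
\[
J_{|\xi|}(g)=\EE\,e^{i|\xi|g\cdot y}=\EE\,e^{i\xi\cdot\sum g_ie_i}.
\]
The coordinate $g_1$ has density $\frac34(1-t^2)$ on $[-1,1]$, as does a coordinate of a uniform point in the unit ball of $\R^3$. Hence $\EE_gJ_{|\xi|}$ is the characteristic function of the bounded continuous probability density
\[
f(x)=\tfrac3{4\pi}\varphi(|x|^2)\ \text{ on }\R^3,\qquad\varphi(t)=\EE\bigl[|y|^{-3}\mathbf 1_{|y|^2>t}\bigr].
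\]
The same holds for $\EE_gJ_{|\xi|}^2\ge0$, with $y-y'$ in place of $y$. Fourier inversion now gives
\[
k_0=\tfrac{4\pi}3\|f\|_{L^2}^2,\qquad\operatorname{tr}K=\EE|y-y'|^{-3},\qquad K1(g)=\EE\,\varphi\bigl(|{\textstyle\sum}g_ie_i|^2\bigr).
\]

\emph{The bound on $k_0$.} We have $\int|x|^2f=\frac35\EE|y|^2=1$. Therefore
\[
\tfrac43\le\int(\tfrac73-|x|^2)_+f\,dx\le\Bigl(\tfrac{32\pi}{105}(\tfrac73)^{7/2}\Bigr)^{1/2}\|f\|_{L^2},
\]
which gives $k_0\ge\frac{10}7(\frac37)^{3/2}>0.4$.

\emph{The trace.} We use a classical crossing argument (cf.\ \cite{KN}). The coordinates of $y-y'$ have density $\frac12(1-\frac{|t|}2)_+$. Let
\[
\vartheta(t)=\tfrac12e^{-\pi t^2/4}-\tfrac12(1-\tfrac{|t|}2)_+,\qtq{so that}\int\vartheta=0,\quad\int t^2\vartheta=\tfrac2\pi-\tfrac23<0.
\]
The function $-\frac\pi4t^2-\log(1-\frac t2)$ vanishes at $0$ and has at most two critical points. Also $\vartheta>0$ for small $t>0$ and for $t\ge2$. Hence $\vartheta$ has the signs $+,-,+$ on $(0,\infty)$, changing at two points $t_1<t_2$.

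Let $H$ be convex and decreasing, and let $\ell$ be the affine function that agrees with $H$ at $t_1^2$ and $t_2^2$. Then $(H-\ell)(t^2)\vartheta(t)\ge0$ and $\int\ell(t^2)\vartheta\ge0$, so $\int H(t^2)\vartheta\ge0$. Apply this to $H(t)=(a+t)^{-3/2}$, $a>0$, one coordinate at a time. Since $|S^4|=\frac{8\pi^2}3$, we get
\[
\operatorname{tr}K\le\tfrac1{32}\int_{\R^5}|v|^{-3}e^{-\pi|v|^2/4}\,dv=\tfrac\pi6.
\]

\emph{The function $K1$.} In polar coordinates,
\[
\varphi'(t)=-\tfrac{\pi^2}{24}(1-\pi_0(t)),\qquad\pi_0(t)=\mathbb P\bigl(\max_i|g_i|>t^{-1/2}\bigr).
\]
We have $\pi_0(t)=0$ for $t\le1$. For $t=v^{-2}>1$ the union bound gives $\pi_0(t)\le\frac52(1-v)^2(2+v)$, and so
\[
\frac{\pi_0(t)}{t-1}\le\frac52\cdot v^2(1-v)\cdot\frac{2+v}{1+v}\le\frac58.
\]
Indeed, the last two factors are at most $\frac18$ and $2$ when $v\le\frac12$, and at most $\frac4{27}$ and $\frac53$ when $v\ge\frac12$. Thus
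\[
0\le\varphi(t)-\varphi(1)+\tfrac{\pi^2}{24}(t-1)\le\tfrac{5\pi^2}{384}(t-1)^2.
\]
The random variable $|\sum g_ie_i|^2$ has mean $1$ and variance $\frac23(1-\sum g_i^4)\le\frac8{15}$. It follows that $0\le K1-\varphi(1)\le\frac{\pi^2}{144}$. The standard deviation of $K1$ is at most half the length of this interval, which proves \eqref{three}.
\end{proof}

Next we bound the distance of a tensor from the radial functions. Let $(h_k)_{k\ge0}$ be the orthonormal basis of $L^2(0,\infty)$ obtained by normalizing the even Hermite functions $L_k^{-1/2}(\rho^2)e^{-\rho^2/2}$. Then $h_0$ is a Gaussian, $\PP(h_0)=1$, and $(D+\frac12)h_0$ is a nonzero multiple of $h_1$.

We decompose a real $\Phi\in L^2(\R_+^5)$ as $\Phi^0+\Phi'+\Phi''$. The three parts collect the basis elements $h_{k_1}\otimes\dots\otimes h_{k_5}$ having, respectively, no nonzero index, one or two nonzero indices, and at least three.

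\begin{lemma}\label{L:tensor}
If no basis element containing the factor $h_1$ occurs in $\Phi$, then
\[
\|(1-\Pi)\Phi\|\ge\sqrt{\tfrac47}\,\|\Phi'\|-\sqrt{\tfrac37}\,\|\Phi''\|.
\]
\end{lemma}

\begin{proof}
Let $a_k=4^{-k}\binom{2k}k$ and $A_k=\frac13(2k+1)(2k+3)a_k$. These are the Taylor coefficients of $(1-t)^{-1/2}$ and $(1-t)^{-5/2}$. By the addition formula for Laguerre polynomials, the radial functions have the orthonormal basis
\[
R_k=A_k^{-1/2}\sum_{k_1+\dots+k_5=k}\ \bigotimes_{i=1}^5a_{k_i}^{1/2}h_{k_i},\qquad k\ge0.
\]
Let $m_k$ be the squared norm of the part of $R_k$ that has one or two nonzero indices, none equal to $1$. Then $m_0=m_1=0$ and $m_2=\frac37$. For $k\ge3$, the identity $\sum_ia_ia_{k-i}=1$ gives
\[
A_km_k=5a_k+10(1-2a_k-a_{k-1})\le10-25a_k.
\]
So $m_k\le\frac37$ provided that $a_k(4k^2+8k+178)\ge70$. This holds because $\sqrt k\,a_k$ is increasing, $\sqrt3\,a_3>0.54$, and
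\[
130\sqrt k\le\tfrac{65}2(k+4)\le4k^2+8k+178.
\]
Treating each total degree separately, we conclude that $\|\Pi\Phi'\|^2\le\frac37\|\Phi'\|^2$.

We may assume $\Phi'\ne0$. Let $e$ be the unit vector in the direction of $(1-\Pi)\Phi'$. Then $\langle e,\Phi^0\rangle=0$ and $\langle e,\Phi'\rangle\ge\sqrt{4/7}\,\|\Phi'\|$. Since $\Phi''\perp\Phi'$, this forces $|\langle e,\Phi''\rangle|\le\sqrt{3/7}\,\|\Phi''\|$. Finally, $\|(1-\Pi)\Phi\|\ge\langle e,\Phi\rangle$.
\end{proof}

\begin{proposition}\label{P:exist}
There is a nonzero $n_*\ge0$ in $L^2$ such that $n_*=\T_8(n_*)$ and $\langle n_*,h_0\rangle^2\ge\frac{35}{36}\|n_*\|^2$. The kernel of $\LL:=1-\T_8'(n_*)$ in $L^2$ has real dimension at most $3$.
\end{proposition}

\begin{proof}
\emph{Existence.} For real $n$, let $c(n)=\sup_\lambda\langle n^\lambda,h_0\rangle$. This is continuous in $n$, and the supremum is attained when it is positive. Let $P$ be the supremum of $\PP$ over
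\[
\mathcal U=\{n\text{ real}:\ \|n\|=1,\ c(n)\ge\sqrt{35}/6\}.
\]
Then $1\le P\le1.011$. After dilations, a maximizing sequence has a subsequence converging weakly to some $n$ with $\langle n,h_0\rangle\ge\sqrt{35}/6$. By local compactness we may assume that the images under $\E$ converge almost everywhere. Put $m=\|n\|^2\ge\frac{35}{36}$. The Brezis--Lieb lemma \cite{BL} gives
\[
P\le Pm^5+1.011(1-m)^5,
\]
which forces $m=1$. So $n$ is a maximizer.

The function $(\E n)^5$ is the Fourier transform of the fivefold convolution of a measure on the paraboloid. By Plancherel's theorem, $\PP(n)\le\PP(|n|)$. We may therefore take $n\ge0$. After a further dilation, $c(n)=\langle n,h_0\rangle$. Then $n\perp h_1$, and we write $\langle n,h_0\rangle^2=1-s^2$ with $0\le s\le\frac16$.

For $\Phi_0=n^{\otimes5}$ we have
\[
\|\Phi_0'\|^2=5s^2(1-s^2)^4+10s^4(1-s^2)^3\ge5s^2(1-2s^2),\qquad\|\Phi_0''\|^2\le10s^6.
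\]
If $s=\frac16$, Lemma~\ref{L:tensor} gives $\|(1-\Pi)\Phi_0\|\ge0.755\cdot0.36-0.015>\frac14$. Then $P<1$ by Lemma~\ref{L:K}, a contradiction. Thus $n$ is an interior point of $\mathcal U$ in the real unit sphere. Since $\T_8$ commutes with complex conjugation, $\T_8(n)$ is real, and hence is a positive multiple of $n$. A positive multiple $n_*$ of $n$ therefore solves the equation.

\emph{The kernel.} The symmetric operator $\LL$ preserves real functions and purely imaginary functions. Since $\LL n=-8n$, real kernel elements are orthogonal to $n$. We will show that $\LL(\iota\phi)\ne0$ whenever $\iota\in\{1,i\}$ and $\phi$ is a real unit vector orthogonal to $n$ and $h_1$. The real part of the kernel then has dimension at most one, and the imaginary part at most two.

Expand
\[
(n+t\iota\phi)^{\otimes5}=\Phi_0+\sqrt5\,t\iota\,\Phi_1+\sqrt{10}\,t^2\iota^2\,\Phi_2+O(t^3),
\]
where $\Phi_0,\Phi_1,\Phi_2$ are orthonormal. The coefficient of $t^2$ in $\PP(n+t\iota\phi)$ is $5P\langle\T_8'(n_*)\iota\phi,\iota\phi\rangle$. So $\LL(\iota\phi)=0$ would imply
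\begin{equation}\label{hess}
P=\langle\KK\Phi_1,\Phi_1\rangle\pm\tfrac{2\sqrt{10}}5\langle(\KK-P)\Phi_0,\Phi_2\rangle.
\end{equation}
Since $0\le\KK\le1.011$ and $P\ge1$,
\[
\|(\KK-P)\Phi_0\|^2\le P(1.011-P)\le0.011<0.105^2.
\]
Next, $\phi\perp n$ gives $|\langle\phi,h_0\rangle|\le s$, so $\|\Phi_1^0\|^2\le5s^2\le\frac5{36}$. In each of the five summands of $\Phi_1$, three nonzero indices require at least two among the four factors $n$. Hence $\|\Phi_1''\|\le\sqrt5\sqrt6\,s^2<0.153$, and then $\|\Phi_1'\|>0.915$. Lemma~\ref{L:tensor} yields
\[
\|(1-\Pi)\Phi_1\|\ge0.755\cdot0.915-0.655\cdot0.153>0.59.
\]
By Lemma~\ref{L:K}, the right side of \eqref{hess} is at most $0.85+1.27\cdot0.105<1$. This contradicts $P\ge1$.
\end{proof}

From now on we write $W=\E n_*$ and
\[
\zeta_1=in_*,\qquad\zeta_2=(D+\tfrac12)n_*,\qquad\zeta_3=i\rho^2n_*.
\]
The next proposition completes the proof of Theorem~\ref{T4}, with $Q$ corresponding to $(2\pi^2)^{1/8}n_*$.

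\begin{proposition}\label{P:W}
The following hold.

\noindent{\rm(i)} $|W|+|\nabla W|+|\Delta W|\lesssim\jz^{-1}$.

\noindent{\rm(ii)} $n_0:=n_*(0)>0$.

\noindent{\rm(iii)} The $\zeta_l$ form a basis of $\ker\LL$. They and $n_*$ satisfy the conclusions of Lemma~\ref{L:weight}, and $\zeta_1(0)=in_0$, $\zeta_2(0)=\frac12n_0$.

\noindent{\rm(iv)} $\LL$ is an isomorphism of $X_\perp=\{\phi\in X:\langle\phi,\zeta_l\rangle=0,\ l=1,2,3\}$.
\end{proposition}

\begin{proof}
(i) Let $r=|x|$ and $r'=|x'|$. The kernel of $\E\E^*$ is
\[
\int_0^\infty e^{-i(\sigma-\sigma')\rho^2}j(\rho r)j(\rho r')\,d\rho
=\frac{c_\pm}{rr'|\sigma-\sigma'|^{1/2}}\int_{-r}^r\!\int_{-r'}^{r'}e^{\frac{i(t+t')^2}{4(\sigma-\sigma')}}\,dt'\,dt.
\]
Since Fresnel integrals are bounded, this is $O((|\sigma-\sigma'|^{1/2}+r+r')^{-1})$. Thus $|\E\E^*G|\le I|G|$, where $I$ is convolution with $C|z|^{-1}\in L^{5,\infty}$. The operator $I$ maps $L^a$ to $L^q$ for $5<q<\infty$ and $\frac1a=\frac1q+\frac45$, and it maps $L^1\cap L^2$ to $L^\infty$.

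We have $W\in L^{10}$ and $|W|\le I(|W|^9)$. Fix $q\in(5,\infty)$. Split $|W|^8=V_1+V_2$ with $V_1,V_2\ge0$, where $V_2W$ is bounded with compact support and $V_1$ is small in $L^{5/4}$. Then $f\mapsto I(V_1f)$ has norm at most $\frac12$ on both $L^{10}$ and $L^q$. Iterating $|W|\le I(V_1|W|)+I(V_2|W|)$ shows that $W\in L^q$. Hence $|W|^8$ and $|W|^9$ lie in $L^1\cap L^2$, and $W$ is bounded.

Let $M(R)=\sup_{|z|\ge R}|W|$. Splitting the convolution at $|z'|=R/2$ gives
\[
M(R)\le CR^{-1}+\tfrac14M(R/2)\qtq{for large}R,
\]
and so $|W|\lesssim\jz^{-1}$.

By \eqref{dual}, $n_*\in X$. By Lemma~\ref{L:N}, $\rho^3n_*\in L^2$, so $\rho^2n_*\in L^1$ and $\partial_\sigma W=i\Delta W$ is bounded. Therefore
\[
|\Delta W|=|\E\E^*\partial_\sigma F_8(W)|\lesssim I(\jz^{-8})\lesssim\jz^{-1}.
\]
The bound on $\nabla W$ follows from the interior gradient estimate for $\Delta$ on unit balls.

(ii) By (i), $\|F_8(W)\|_*<\infty$, so Lemma~\ref{L:weight} applies to $n_*$. The function $W$ is the Fourier transform of a finite measure $\mathfrak m\ge0$ on the paraboloid $\{(|\xi|^2,\xi)\}$, with density $c|\xi|^{-2}n_*(|\xi|)$. Since $W^4,W^5\in L^2$,
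\[
n_0=\int W^5\,\overline{W^4}\,dz=c\int\mathfrak m^{*5}\,\mathfrak m^{*4},
\]
where both convolutions are nonnegative $L^2$ functions.

Let $\lambda=\sqrt5/2$ and $n=n_*/\|n_*\|$. Since $\|n-h_0\|<0.2$ and $\langle h_0,h_0^\lambda\rangle>0.9$, we have $\langle n,n^\lambda\rangle>0$. So there is $\rho_0>0$ with $n_*(\rho_0)>0$ and $n_*(\lambda\rho_0)>0$. Choose five vectors of length $\rho_0$ with sum zero, and four vectors of length $\lambda\rho_0$ with sum zero. The map $(\xi_i)\mapsto(\sum|\xi_i|^2,\sum\xi_i)$ is a submersion at both configurations and sends both to $(5\rho_0^2,0)$. Both convolutions are thus bounded below near this point, and $n_0>0$.

(iii) The bounds on $n_*$ show that $\zeta_l\in L^2\cap X$ and give the values at $0$. The $\zeta_l$ are independent, and differentiating the three symmetries shows that they lie in $\ker\LL$. They form a basis by Proposition~\ref{P:exist}. Since $\jz^{-3/7}\in B$, part (i) gives
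\begin{equation}\label{Wweight}
[W]_{\jz^{4/7}}<\infty.
\end{equation}
By Lemma~\ref{L:prod}, $\|F_8'(W)\E\zeta_l\|_*<\infty$. So Lemma~\ref{L:weight} applies to $\zeta_l=\E^*[F_8'(W)\E\zeta_l]$.

(iv) If $\phi_k\rightharpoonup0$ in $X$, then $\E\phi_k\to0$ pointwise and boundedly. Since $F_8'(W)\in L^1\cap L^{10/7}$, \eqref{dual} shows that $\T_8'(n_*)$ is compact on $X$ and maps $X$ into $L^2$. Hence $\LL$ is Fredholm of index zero on $X$, with kernel spanned by the $\zeta_l$. By symmetry its range lies in $X_\perp$, which is a complement of the kernel.
\end{proof}

\section{Self-similar profiles}\label{S:T3}

We now prove Theorem~\ref{T3}. For $b=\delta^2>0$ and $\mu=\alpha+i\omega$, define
\[
\A=\rho^2+ib(\mu-1-D).
\]
We look for $q\in X$ close to $n_*$ such that
\begin{equation}\label{qeq}
\A q=\rho^2\T_p(q).
\end{equation}
Given such a $q$, the function $m=(2\pi^2/b)^{1/p}e^{i\rho^2/(2b)}q$ satisfies
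\[
i(\mu-1-D)m=\tfrac{\rho^2}{2\pi^2}\T_p(m),
\]
because $\T_p$ commutes with multiplication by $e^{it\rho^2}$. This is \eqref{profile}.

In this section $|\alpha-\frac12|\le\frac1{20}$, $0\le\omega\le\frac12$ and $0<\delta<1$. The homogeneous solution $\rho^{\mu-1}e^{-i\rho^2/(2b)}$ does not belong to $X$, so $\A$ is injective on $X$. A right inverse is
\begin{equation}\label{Ainv}
\A^{-1}f(\rho)=-\frac ib\int_1^\infty e^{i\rho^2(t^2-1)/(2b)}\,t^{-\mu}f(t\rho)\,dt.
\end{equation}
For $t\ge1$ we have $\|f(t\,\cdot)\|_X\le t^{-3/5}\|f\|_X$. Since $\alpha+\frac35>1$, the operator $b\A^{-1}$ is uniformly bounded on $X$. It is also uniformly bounded on $L^1$. We put
\begin{equation}\label{crude}
\mathcal SG=\A^{-1}[\rho^2\E^*G],\qtq{so that}\|\mathcal SG\|_X\lesssim\delta^{-2}\|G\|_{(1)}
\end{equation}
by \eqref{basic}. For decaying $G$ the loss $\delta^{-2}$ can be avoided, thanks to the next lemma.

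\begin{lemma}\label{L:R}
For $f\in Y$, the equation $\A\,\RR f=-ib(\mu-1-D)f$ has a unique solution $\RR f\in X$, and
\[
\|\RR f\|_X\lesssim\delta^{3/5}\|f\|_Y.
\]
If $\zeta$ is bounded and continuous on $[0,\infty)$, then, uniformly in $\mu$ as $\delta\to0$,
\begin{equation}\label{point}
\langle\RR f,\zeta\rangle=\delta\Re\bigl[c(\mu)f(0)\overline{\zeta(0)}\bigr]+o(\delta),\qquad
c(\mu)=\frac{\pi e^{i\pi/4}}{2\sqrt2}\,(1-\mu)\frac{\Gamma(\frac\mu2)}{\Gamma(\frac{\mu+1}2)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $h=-\frac{ib}{b+\rho^2}(\mu-1-D)f$. A direct computation shows that the solution is
\[
\RR f=h+b\A^{-1}\bigl[h-i(\mu-1-D)h\bigr].
\]
Moreover,
\[
|h|+|Dh|\lesssim\frac b{b+\rho^2}\bigl(|f(0)|+\rho\,\ell(\rho)\bigr)\qtq{with}\|\ell\|_{L^2}\le\|f\|_Y.
\]
The first term has $X$ norm $O(\delta^{3/5})\|f\|_Y$. The second has $X$ norm $O(\delta^{11/10})\|f\|_Y$ and $L^1$ norm $O(\delta^{3/2})\|f\|_Y$. This proves the bound in $X$. Applied to $f-f(0)$, it also gives
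\[
\|\RR f-f(0)\RR1\|_{L^1}\lesssim\delta^{3/2}\|f\|_Y.
\]

It remains to study $\RR1$. Consider the improper integral
\[
\gamma(y)=(1-\mu)\int_1^\infty e^{iy^2(t^2-1)/2}\,t^{-\mu}\,dt,\qquad0\le\arg y\le\tfrac\pi4.
\]
Integrate by parts on $t\ge\max(1,|y|^{-1})$. This shows that $\gamma$ is holomorphic in the open sector and continuous up to its sides, with $|\gamma(y)|\lesssim\min(|y|^{\alpha-1},|y|^{-2})$. In view of \eqref{Ainv}, the function $\gamma(\rho/\delta)$ solves the equation defining $\RR1$. It lies in $X$, so it equals $\RR1$. Rotating the contour to $\arg y=\frac\pi4$, we find
\[
\int_0^\infty\gamma(y)\,dy=(1-\mu)e^{i\pi/4}\sqrt{\tfrac\pi2}\int_1^\infty\frac{t^{-\mu}\,dt}{\sqrt{t^2-1}}=c(\mu).
\]
Now \eqref{point} follows by dominated convergence.
\end{proof}

Since $\A(f+\RR f)=\rho^2f$, Lemma~\ref{L:weight} and the injectivity of $\A$ give
\begin{equation}\label{fine}
\mathcal SG=\E^*G+\RR\E^*G\qtq{whenever}\|G\|_*<\infty.
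\end{equation}

We can now fix the parameters. By the reflection formula for $\Gamma$, the number $c(\frac12+i\omega)$ is a positive multiple of
\begin{equation}\label{cline}
(1-2i\omega)(1+ie^{-\pi\omega})=1+2\omega e^{-\pi\omega}+i(e^{-\pi\omega}-2\omega).
\end{equation}
So there is $\alpha_1\in(0,\frac1{20}]$ such that, for $|\alpha-\frac12|\le\alpha_1$,
\begin{equation}\label{signs}
\Re c>0\ \text{ for }0\le\omega\le\tfrac12,\qquad\Im c>0\ \text{ at }\omega=0,\qquad\Im c<0\ \text{ at }\omega=\tfrac12.
\end{equation}
Since $n_0>0$, we can choose $0<\lambda_1<\lambda_2$ such that, for all these $\mu$,
\begin{equation}\label{lambdas}
10\lambda_1n_0^2\Re c(\mu)<\|n_*\|_{L^2}^2<10\lambda_2n_0^2\Re c(\mu).
\end{equation}
We take
\[
p=8+\eps,\qquad\delta=\lambda\eps,\qquad(\omega,\lambda,\alpha)\in\mathcal B:=[0,\tfrac12]\times[\lambda_1,\lambda_2]\times[\tfrac12-\alpha_1,\tfrac12+\alpha_1].
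\]
All error terms below are uniform on $\mathcal B$ as $\eps\downarrow0$.

Write $q=n_*+\phi$ and $w=W+\E\phi$. Equation \eqref{qeq} says that $q=\mathcal SF_p(w)$. Equivalently, $\LL\phi=\Psi(\phi)$, where
\[
\Psi(\phi)=\mathcal SF_p(w)-\E^*\bigl[F_8(W)+F_8'(W)\E\phi\bigr].
\]

\begin{lemma}\label{L:Psi}
Fix $M>0$. For $\|\phi\|_X\le M\delta^{3/5}$ we have $\|\Psi'(\phi)\|_{X\to X}\lesssim_M\delta^{3/5}$ and
\begin{equation}\label{Psiexp}
\bigl\|\Psi(\phi)-\RR n_*-\eps\,\E^*[F_8(W)\log|W|]\bigr\|_X\lesssim_M\delta^{6/5}.
\end{equation}
\end{lemma}

\begin{proof}
Since $W$ is bounded, we have $|F_p^{(k)}(W)-F_8^{(k)}(W)|\lesssim\eps|W|^{8.9-k}$ for $k\le2$, and
\[
\bigl|F_p(W)-F_8(W)-\eps F_8(W)\log|W|\bigr|\lesssim\eps^2|W|^8.
\]
In particular $\|F_p(W)-F_8(W)\|_*\lesssim\eps$ by Proposition~\ref{P:W}(i). By \eqref{fine},
\[
\Psi(0)=\RR\E^*F_p(W)+\E^*[F_p(W)-F_8(W)].
\]
So \eqref{Psiexp} at $\phi=0$ follows from \eqref{dual} and Lemmas~\ref{L:weight} and~\ref{L:R}. The general case follows from this one and the bound on $\Psi'$, which we now prove.

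Let $\chi$ be a cutoff, radial in $x$ and with uniformly bounded derivatives, that equals $1$ on $\{|z|\le\delta^{-1}\}$ and is supported in $\{|z|\le2\delta^{-1}\}$. Let $\|\varphi\|_X=1$ and $G=F_p'(w)\E\varphi$. By \eqref{fine},
\begin{align*}
\Psi'(\phi)\varphi={}&\mathcal S[(1-\chi)G]+\RR\E^*[\chi G]+\E^*\bigl[\chi\,(F_p'(w)-F_p'(W))\E\varphi\bigr]\\
&+\E^*\bigl[(\chi F_p'(W)-F_8'(W))\E\varphi\bigr].
\end{align*}

For the first term take $a=\mathbf 1_{|z|\ge1/\delta}$. Since $\|a\jz^{-1}\|_B\lesssim\delta^{3/5}$, we have $[w]_a\lesssim\delta^{3/5}$. By \eqref{crude} and Lemma~\ref{L:prod}, this term is $O(\delta^{-2}\delta^{24/5})$.

For the second and third terms take $a=\jz^{4/7}\mathbf 1_{|z|\le2/\delta}$. By \eqref{Wweight},
\[
[W+t\E\phi]_a\lesssim1+\delta^{\frac35-\frac47}\lesssim1\qtq{for}0\le t\le1.
\]
On the support of $\chi$ we have $\jz^4\le a^{p-1}\le a^p$. Lemma~\ref{L:prod} with $k=1,2$ therefore gives
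\[
\|\chi G\|_*\lesssim1,\qquad\|\chi\,(F_p'(w)-F_p'(W))\E\varphi\|_*\lesssim\|\phi\|_X.
\]
Both terms are $O(\delta^{3/5})$ by Lemmas~\ref{L:weight} and~\ref{L:R}.

Finally, $|\chi F_p'(W)-F_8'(W)|\lesssim\delta\jz^{-7}$ and $\E\varphi$ is bounded. So the last term is $O(\delta)$ by \eqref{dual}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $P_\perp$ be the projection of $X$ onto $X_\perp$ along $\ker\LL$. We have $\|\Psi(0)\|_X\lesssim\delta^{3/5}$. Choose $M$ large and then $\eps$ small. By Proposition~\ref{P:W}(iv) and Lemma~\ref{L:Psi}, the map $\LL^{-1}P_\perp\Psi$ is a contraction of the ball of radius $M\delta^{3/5}$ in $X_\perp$. Its fixed point $\phi$ is continuous on $\mathcal B$, because \eqref{Ainv} is strongly continuous in the parameters. With $q=n_*+\phi$, the residual
\[
\Xi:=q-\mathcal SF_p(w)=\LL\phi-\Psi(\phi)
\]
belongs to $\ker\LL$ and is $O(\delta^{3/5})$. We must choose the parameters so that $\Xi=0$.

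\emph{The first two conditions.} We have $\langle\Xi,\zeta_l\rangle=-\langle\Psi(\phi),\zeta_l\rangle$. The logarithmic term in \eqref{Psiexp} is orthogonal to $\zeta_1$, since $\E\zeta_1=iW$. To pair it with $\zeta_2$, let $H(t)=\frac1{10}t^{10}\log t-\frac1{100}t^{10}$, so that $H'(t)=t^9\log t$. By scaling,
\[
\int H(|\E n_*^{\,r}|)\,dz=\int H(|W|)\,dz-\frac{\log r}{20}\int|W|^{10}\,dz.
\]
We may differentiate at $r=1$, because $|W|\lesssim\jz^{-1}$ and $\E\zeta_2$ is bounded. Since $\int|W|^{10}=\|n_*\|_{L^2}^2$, this gives
\[
\bigl\langle\E^*[F_8(W)\log|W|],\zeta_2\bigr\rangle=-\tfrac1{20}\|n_*\|_{L^2}^2.
\]
From \eqref{point} and \eqref{Psiexp} we conclude that
\begin{align}
\delta^{-1}\langle\Xi,\zeta_1\rangle&=-n_0^2\Im c(\mu)+o(1),\label{B1}\\
20\eps^{-1}\langle\Xi,\zeta_2\rangle&=\|n_*\|_{L^2}^2-10\lambda n_0^2\Re c(\mu)+o(1).\label{B2}
\end{align}

\emph{The third condition.} Since $\zeta_3(0)=0$, the expansion \eqref{Psiexp} is too coarse in the direction $\zeta_3$. We use instead the conservation of kinetic energy by the flow of $N$:
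\[
\Im\int_0^\infty\bar q\,\rho^2\T_p(q)\,d\rho=0\qtq{for all}q\in X.
\]
For Schwartz functions, the left side is a multiple of $\int\partial_\sigma|\E q|^{p+2}\,dz=0$. The general case follows by density and Lemma~\ref{L:N}.

We have $\A q=\rho^2\T_p(q)+\A\Xi$. By Proposition~\ref{P:W}(iii), $q$ is therefore locally absolutely continuous, $\bar q\,\A q\in L^1$, and
\[
\Im\int_0^\infty\bar q\,\A\Xi\,d\rho=\Im\int_0^\infty\bar q\,\A q\,d\rho.
\]
Note that $\|\phi\|_{L^2(\delta,\infty)}\le\delta^{-1/10}\|\phi\|_X\lesssim\delta^{1/2}$. As $n_*$ is bounded, there is $\rho_1\in[\delta,2\delta]$ with $\rho_1|q(\rho_1)|^2\lesssim\delta$. Integration by parts gives
\begin{align*}
\Im\int_{\rho_1}^\infty\bar q\,\A q\,d\rho
&=b\Bigl[(\alpha-\tfrac12)\int_{\rho_1}^\infty|q|^2\,d\rho+\tfrac12\rho_1|q(\rho_1)|^2\Bigr]\\
&=b\bigl[(\alpha-\tfrac12)\|n_*\|_{L^2}^2+o(1)\bigr].
\end{align*}
On $(0,\rho_1)$ we have $|\A\Xi|\lesssim b$, $\|\rho^{1/10}q\|_{L^2(0,\rho_1)}\lesssim\delta^{3/5}$, and
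\[
\|\rho\,\T_p(q)\|_{L^2(0,\rho_1)}\lesssim\|\rho n_*\|_{L^2(0,\rho_1)}+\|F_p(w)-F_8(W)\|_{L^{10/7}}\lesssim\delta^{3/5}.
\]
Hence $\int_0^{\rho_1}|q\,\A q|\,d\rho\lesssim\delta^{\frac35+\frac9{10}+\frac35}=o(b)$. We have shown that
\begin{equation}\label{B3}
b^{-1}\Im\int_0^\infty\bar q\,\A\Xi\,d\rho=(\alpha-\tfrac12)\|n_*\|_{L^2}^2+o(1).
\end{equation}

\emph{Conclusion.} The left sides of \eqref{B1}, \eqref{B2} and \eqref{B3} are continuous on $\mathcal B$. Let $\eps$ be small. By \eqref{signs} and \eqref{lambdas}, they take opposite signs on the opposite faces of $\mathcal B$ in the variables $\omega$, $\lambda$ and $\alpha$, respectively. By the Poincar\'e--Miranda theorem they have a common zero.

Since $q\to n_*$ in $X$ and $b\to0$, Proposition~\ref{P:W}(iii) gives
\[
\Im\int_0^\infty\bar q\,\A\zeta\,d\rho=\langle\zeta,\zeta_3\rangle+o(1)\|\zeta\|_{L^2}\qtq{for}\zeta\in\ker\LL.
\]
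At the common zero we thus have $\langle\Xi,\zeta_l\rangle=o(1)\|\Xi\|_{L^2}$ for $l=1,2,3$. As the $\zeta_l$ span $\ker\LL$, this forces $\Xi=0$. So $q$ solves \eqref{qeq}, and $q\ne0$ because it is close to $n_*$. The limit of $\mu$ follows from \eqref{B3}, \eqref{B1} and \eqref{cline}.
\end{proof}

\section{Blowup from Schwartz data}\label{S:T1}

We finally prove Theorems~\ref{T1} and~\ref{T2}. Two things remain to be done: to restore the weight $\psi$, and to replace $U$ by Schwartz data. A stable manifold argument does both. Arguments of this type are standard in self-similar blowup; see \cite{MRRS,Li}.

We treat the two theorems together. For Theorem~\ref{T1}, take $d_{\rm av}=1$, $\psi=\mathbf 1_{[0,1]}$ and $\sigma_0=\frac{1-T}2$. For Theorem~\ref{T2} we may assume that $\psi(\sigma_0)>0$, since complex conjugation replaces $(d_{\rm av},\psi(\sigma))$ by $(-d_{\rm av},-\psi(-\sigma))$.

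Fix $p$, $U$ and $\mu$ as in Theorem~\ref{T3}, and let $\nu=p\alpha-2>1$. For a large parameter $L_0$ set
\[
\tau=\tfrac1\nu\log\tfrac T{T-t},\qquad\theta(t)=\sigma_0+d_{\rm av}(T-t),\qquad\kappa^p=\frac{L_0^2}{\nu T\psi(\sigma_0)},
\]
and write
\begin{equation}\label{ansatz}
v(t,x):=e^{i\theta(t)\Delta}u(t,x)=\kappa e^{\mu\tau}V(\tau,L_0e^\tau x).
\end{equation}
Equation \eqref{gen} on $[0,T)$ is equivalent to $i\partial_tv=N_{\psi(\theta(t)+\cdot)}(v)$. This in turn is equivalent to
\begin{equation}\label{Veq}
\partial_\tau V=-(\mu+x\cdot\nabla)V-iN_{\psi_\tau}(V),\qquad
\psi_\tau(\sigma)=\frac{\psi(\theta(t)+L_0^{-2}e^{-2\tau}\sigma)}{\psi(\sigma_0)},
\end{equation}
for $\tau\ge0$. In both theorems,
\begin{equation}\label{window}
|\psi_\tau(\sigma)-1|\lesssim\min\{1,\ \eps_1e^{-\tau}(1+|\sigma|)\}.
\end{equation}
For Theorem~\ref{T1} this holds with $\eps_1=\frac2{1-T}L_0^{-2}$, since $\theta(t)\in[\frac{1-T}2,\frac{1+T}2]$. For Theorem~\ref{T2} it holds with $\eps_1=|d_{\rm av}|T+L_0^{-2}$. In either case we may assume that $\eps_1$ is as small as we like.

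\begin{lemma}\label{L:decay}
We have $\|e^{i\sigma\Delta}U\|_{L^\infty}\lesssim(1+|\sigma|)^{-1/7}$.
\end{lemma}

\begin{proof}
Let $m$ correspond to $U$. By \eqref{profile} and Lemma~\ref{L:N}, both $m$ and $Dm$ lie in $X\subset L^1$. This settles the case $|\sigma|\le1$. For $R>1$, the frequencies outside $[R^{-1},R]$ contribute $O(R^{-2/5})$ to $\E m$, by the Cauchy--Schwarz inequality. On $[R^{-1},R]$, the supremum and the variation of $m$ are $O(R)$. Since $j(\rho r)$ is an average of exponentials $e^{i\rho t}$, van der Corput's lemma bounds this part by $CR|\sigma|^{-1/2}$. Take $R=|\sigma|^{5/14}$.
\end{proof}

\begin{proposition}\label{P:stable}
There are $\eta_1>0$ and a finite-dimensional space $E$ of radial Schwartz functions with the following property. If $\eps_1$ and $\|\phi_0\|_X$ are sufficiently small, then there are $e\in E$ with $\|e\|_X\le1$ and a mild solution $V\in C([0,\infty);X)$ of \eqref{Veq} such that
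\[
V(0)=U+\phi_0+e\qtq{and}\|V(\tau)-U\|_X\le e^{-\eta_1\tau}.
\]
\end{proposition}

\begin{proof}
The operator $-(\mu+x\cdot\nabla)$ generates the group $S_0(\tau)\phi=e^{-\mu\tau}\phi(e^{-\tau}x)$ on $X$, and $U$ lies in its domain. For $\tau\ge0$,
\[
\|S_0(\tau)\|\le e^{-(\alpha-2/5)\tau}\le e^{-\tau/20}.
\]
Let $S(\tau)$ be the group generated by $-(\mu+x\cdot\nabla)-iN'(U)$. Since $N'(U)$ is compact, Duhamel's formula shows that $S(1)-S_0(1)$ is compact. Hence, outside the disc of radius $e^{-1/20}$, the spectrum of the complexification of $S(1)$ consists of isolated eigenvalues of finite algebraic multiplicity.

Choose $\eta_1\in(0,\frac1{28})$ so that no eigenvalue has modulus $e^{-\eta_1}$. Let $P_u$ be the Riesz projection for the spectrum outside this circle, and let $P_s=1-P_u$. The projection $P_u$ is real, has finite rank, and commutes with $S(\tau)$. For some $\eta_2>0$ and all $\tau\ge0$,
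\begin{equation}\label{dich}
\|S(\tau)P_s\|\lesssim e^{-(\eta_1+\eta_2)\tau},\qquad\|S(-\tau)P_u\|\lesssim e^{(\eta_1-\eta_2)\tau}.
\end{equation}
Radial Schwartz functions are dense in $X$. So there is a space $E$ of such functions for which $P_u:E\to P_uX$ is bijective. Let $\Theta$ denote the inverse.

With $V=U+\phi$, equation \eqref{Veq} becomes the linear equation for $S(\tau)$ with the forcing term
\[
\mathcal Q(\tau,\phi)=-i\bigl[N_{\psi_\tau}(U+\phi)-N(U)-N'(U)\phi\bigr].
\]
This is continuous in $\tau$, because $\tau\mapsto\psi_\tau$ is bounded in $L^\infty$ and continuous in $L^1_{\rm loc}$. By \eqref{window} and Lemma~\ref{L:decay},
\[
|\psi_\tau-1|\,|e^{i\sigma\Delta}U|^{1/4}\lesssim(\eps_1e^{-\tau})^{1/28}.
\]
So Lemma~\ref{L:N} gives, for $\|\phi\|_X\le1$,
\begin{equation}\label{Qbd}
\|\mathcal Q(\tau,0)\|_X\lesssim\eps_1^{1/28}e^{-\tau/28},\qquad\|\partial_\phi\mathcal Q(\tau,\phi)\|_{X\to X}\lesssim\eps_1^{1/28}+\|\phi\|_X.
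\end{equation}

Consider the continuous paths $\phi$ with $\sup_\tau e^{\eta_1\tau}\|\phi(\tau)\|_X\le r$, with the metric given by this norm. Write $\mathcal Q(s)=\mathcal Q(s,\phi(s))$ and define
\begin{align*}
e[\phi]&=-\Theta\Bigl(P_u\phi_0+\int_0^\infty S(-s)P_u\mathcal Q(s)\,ds\Bigr),\\
\Phi\phi(\tau)&=S(\tau)P_s(\phi_0+e[\phi])+\int_0^\tau S(\tau-s)P_s\mathcal Q(s)\,ds-\int_\tau^\infty S(\tau-s)P_u\mathcal Q(s)\,ds.
\end{align*}
By \eqref{dich} and \eqref{Qbd}, the norms of $e[\phi]$ and $\Phi\phi$ are $O(\|\phi_0\|_X+\eps_1^{1/28}+r^2)$, and $\Phi$ has Lipschitz constant $O(\eps_1^{1/28}+r)$. Thus $\Phi$ is a contraction if $r$, and then $\eps_1$ and $\|\phi_0\|_X$, are small. Its fixed point gives a mild solution. By the definition of $e[\phi]$, its initial value is $\phi_0+e[\phi]$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
Fix a small $\phi_0\in X$ such that $U+\phi_0$ is Schwartz, and apply Proposition~\ref{P:stable}. As $L_0\to\infty$, the data $V(0)$ stay in a bounded subset of a fixed finite-dimensional space of Schwartz functions.

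Define $v$ and $u$ by \eqref{ansatz}. Then $v(t)=\kappa[S_0(-\tau)V(\tau)](L_0\,\cdot)$ belongs to $C^1([0,T);X)$ and solves $i\partial_tv=N_{\psi(\theta(t)+\cdot)}(v)$. The right side is continuous with values in $H^2$, and $v(0)$ is Schwartz. Hence $u\in C([0,T);H^2)$ is the solution of \eqref{gen} with the radial Schwartz data $u_0=e^{-i\theta(0)\Delta}v(0)$.

For $0\le s\le2$, \eqref{ansatz} gives
\begin{equation}\label{norms}
\|u(t)\|_{\dot H^s}=(\nu T\psi(\sigma_0))^{-\frac1p}\,L_0^{s-s_c}\,e^{(s+\alpha-\frac32)\tau}\,\|V(\tau)\|_{\dot H^s}.
\end{equation}
At $t=0$ this tends to zero as $L_0\to\infty$, for each $0\le s<s_c$. So does
\[
\|xu_0\|_{L^2}\le\|xv(0)\|_{L^2}+2|\theta(0)|\,\|\nabla v(0)\|_{L^2}.
\]
This gives the required smallness of the data.

Finally, $(s_c+\alpha-\frac32)\tau=\frac1p\log\frac T{T-t}$, and $V(\tau)\to U$ in $X\subset\dot H^{s_c}\cap L^\infty(\R^3)$. By \eqref{norms} and \eqref{ansatz}, as $t\uparrow T$,
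\[
(T-t)^{\frac1p}\|u(t)\|_{\dot H^{s_c}}\to(\nu\psi(\sigma_0))^{-\frac1p}\|U\|_{\dot H^{s_c}}>0
\]
and
\[
\|e^{i\theta(t)\Delta}u(t)\|_{L^\infty}=\kappa\bigl(\tfrac T{T-t}\bigr)^{\alpha/\nu}\bigl(\|U\|_{L^\infty}+o(1)\bigr)\to\infty.
\]
Since $\theta(t)\to\sigma_0$, this proves \eqref{rates}. In particular, $u$ cannot be continued in $H^2$ to time $T$.
\end{proof}

\end{document}
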